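\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\numberwithin{prop}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\image}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\iid}{id}
\newcommand{\F}{\mathbb{F}}
\newcommand{\baG}{\bar{G}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\tc}{\tilde{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\triv}{\{1\}}

\begin{document}
\title[Non-inner automorphisms of order $p$]{Minimal resolutions and non-inner automorphisms\\
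of order $p$ for finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite non-abelian $p$-group has a non-inner automorphism of order $p$
(cf. Thm.~A). This answers Problem~4.13 of the Kourovka Notebook, posed by
Ya.G.~Berkovich in 1973. For odd $p$ the automorphism can be chosen trivial on the
centre and on the quotient by a prescribed maximal elementary abelian normal
subgroup (cf. Thm.~B). Both results rest on a property of modules satisfying
$\dim H^1\leq\dim H^0$ (cf. Thm.~C), which is obtained by applying the transfer to a
minimal resolution.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}
Let $G$ be a finite non-abelian $p$-group. By a theorem of W.~Gasch\"utz
(cf. \cite{gas}), the order of the group $\Out(G)$ in the extension
\begin{equation}
\label{eq:out}
\triv\longrightarrow\Inn(G)\longrightarrow\Aut(G)\longrightarrow\Out(G)\longrightarrow\triv
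\end{equation}
is divisible by $p$. Ya.G.~Berkovich asked whether some element of order $p$ of
$\Out(G)$ lifts to an element of order $p$ of $\Aut(G)$ (cf. \cite[Problem~4.13]{kour}).
The assertion that this is always so has become known as the {\it non-inner
automorphism conjecture}. In this paper we prove it for all primes (cf. \S\ref{ss:end}).

\begin{thmA}
Every finite $p$-group of order at least $p^2$ has a non-inner automorphism of order $p$.
\end{thmA}

The earlier results we are aware of impose conditions on the structure of $G$.
The conjecture was proved for groups of class $2$ by H.~Liebeck and A.~Abdollahi
(cf. \cite{lie}, \cite{abd:2}), for groups of class $3$ in \cite{agw}, for regular groups
(cf. \cite{sch:reg}, \cite{ds}), for groups with $G/Z(G)$ powerful (cf. \cite{abd:pow}),
for groups of coclass $2$ (cf. \cite{cc2}), and for groups of coclass $3$ if $p\neq3$
(cf. \cite{cc3}). M.~Deaconescu and G.~Silberberg reduced it to groups satisfying
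$C_G(Z(\Phi(G)))=\Phi(G)$ (cf. \cite{ds}). Of these results we use only the case of
$2$-groups of class at most $3$.

P.~Schmid showed that the outer automorphism in Gasch\"utz' theorem can be chosen to
fix the centre elementwise (cf. \cite{sch:out}). For odd primes this is compatible with
Theorem~A (cf. Thm.~\ref{thm:odd}).

\begin{thmB}
Let $p$ be odd, let $G$ be a finite non-abelian $p$-group, and let $A$ be maximal
among the elementary abelian normal subgroups of $G$. Then $G$ has a non-inner
automorphism of order $p$ which induces the identity on $Z(G)$ and on $G/A$.
\end{thmB}

The quaternion group of order $8$ shows that Theorem~B does not extend to $p=2$.

The use of derivations in this problem goes back to Gasch\"utz and Schmid. Every
derivation $G/A\to A$ defines an automorphism of order dividing $p$. If all these
automorphisms are inner and $p$ is odd, a short count gives
$\dim H^1(G/A,A)\leq\dim H^0(G/A,A)$. The following theorem shows that this
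inequality is very restrictive (cf. Thm.~\ref{thm:bal}).

\begin{thmC}
Let $Q$ be a finite $p$-group, and let $A\neq0$ be a finite $\F_p[Q]$-module with
$\dim H^1(Q,A)\leq\dim H^0(Q,A)$. Let $K\neq\triv$ be a normal subgroup of $Q$ which
acts trivially on $A$. Then
\begin{itemize}
\item[(i)] $K$ is cyclic;
\item[(ii)] there is an exact sequence $0\to A\to F\to F\to A\to0$, where $F$ is a
free $\F_p[Q]$-module of rank $\dim H^0(Q,A)$;
\item[(iii)] $A$ is free over every subgroup of order $p$ not contained in $K$.
\end{itemize}
\end{thmC}

The method behind Theorem~C shares some tools with the one by which Th.~Weigel detects the projective
dimension of a module for a pro-$p$ group (cf. \cite[Thm.~A]{wei}). One evaluates a
minimal resolution on subgroups, and uses that on a free module the transfer
identifies coinvariants with invariants and has the socle as its image. In \cite{wei}
this shows that a differential of the resolution vanishes. Here it shows that the
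resolution is periodic.

For odd $p$ the proof is complete after section~\ref{s:odd}. For $p=2$ the derivations
with values in $A$ reduce the problem to a single module of dimension $4$ for the
dihedral group of order $8$ (cf. Prop.~\ref{prop:basis}). In that case the required
automorphism is written down explicitly.


\section{Modules for finite $p$-groups}
\label{s:mod}
In this section $Q$ is a finite $p$-group, and modules are finite left
$\F_p[Q]$-modules. For a subgroup $S$ of $Q$ we put $N_S=\sum_{s\in S}s$ and
\begin{equation}
h^i(S,A)=\dim_{\F_p}H^i(S,A).
\end{equation}
By $A^S$ and $A_S$ we denote the invariants and the coinvariants, and by $d(S)$ the
minimal number of generators of $S$. Note that $\soc(A)=A^Q$.

\subsection{Free modules and the transfer}
\label{ss:free}
The algebra $\F_p[Q]$ is local and self-injective, and its socle is spanned by $N_Q$.
Hence free, projective and injective modules coincide, and one has the following.

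\begin{fact}
\label{fact:free}
\textup{(a)} Let $F$ be a free module. Then $F^S=N_SF$ for every subgroup $S$. If $K$
is normal in $Q$, then $N_K$ induces an isomorphism $F_K\to F^K$ of free
$\F_p[Q/K]$-modules.

\noindent
\textup{(b)} If $a\in A$ and $N_Qa\neq0$, then $a$ generates a free direct summand of $A$.
\end{fact}

Part (b) holds because the annihilator of $a$ meets the socle trivially. It is the case
of \cite[Thm.~A]{wei} in which the group is finite, the module is cyclic and the degree
is $0$.

\subsection{Minimal resolutions}
\label{ss:min}
Let
\begin{equation}
\label{eq:res}
0\longrightarrow A\longrightarrow F^0\overset{u}{\longrightarrow}F^1\longrightarrow F^2\longrightarrow\cdots
\end{equation}
be a minimal injective resolution. Its differentials vanish on the socles, so $F^i$ is
free of rank $h^i(Q,A)$. In particular, $A$ is free if $H^1(Q,A)=0$. The next
inequality is the analogue for modules of Schreier's index inequality.

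\begin{prop}
\label{prop:ineq}
For every subgroup $S$ of $Q$ one has
\begin{equation}
\label{eq:ineq}
h^1(S,A)-h^0(S,A)\leq|Q:S|\cdot\bigl(h^1(Q,A)-h^0(Q,A)\bigr),
\end{equation}
with equality if, and only if, $(F^1)^S\subseteq\image(u)$.
\end{prop}

\begin{proof}
The sequence
\begin{equation}
\label{eq:four}
0\longrightarrow A^S\longrightarrow(F^0)^S\longrightarrow\image(u)^S\longrightarrow H^1(S,A)\longrightarrow0
\end{equation}
is exact, $\image(u)^S\subseteq(F^1)^S$, and $\dim(F^i)^S=|Q:S|\cdot h^i(Q,A)$.
\end{proof}

\begin{thm}
\label{thm:bal}
Let $A\neq0$ satisfy $h^1(Q,A)\leq h^0(Q,A)=n$, and let $K\neq\triv$ be a normal
subgroup of $Q$ acting trivially on $A$. Then one has the following:
\begin{itemize}
\item[(a)] $K$ is cyclic, and $h^1(Q,A)=n$.
\item[(b)] $\coker(u)\simeq A$. In particular, $h^2(Q,A)=n$, and $A$ is generated by
$n$ elements.
\item[(c)] If $c\in Q\setminus K$ has order $p$, then $A$ is free over $\langle c\rangle$.
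\item[(d)] If the restriction $H^1(Q,A)\to H^1(K,A)$ is non-zero, then $A$ has a direct
summand isomorphic to $\F_p[Q/K]$.
\item[(e)] The restriction $H^2(Q,A)\to H^2(S,A)$ is injective for every non-trivial
subgroup $S$ of $K$.
\end{itemize}
\end{thm}

\begin{proof}
(a) For $S=K$ the left hand side of \eqref{eq:ineq} is $(d(K)-1)\dim A\geq0$, and the
right hand side is at most $0$. Hence both sides vanish.

\noindent
(b) As equality holds in \eqref{eq:ineq} for $S=K$, one has $\image(u)^K=(F^1)^K$. Thus
\eqref{eq:four} and Fact~\ref{fact:free}(a) give isomorphisms of $\F_p[Q]$-modules
\begin{equation}
\label{eq:per}
H^1(K,A)\simeq\coker\bigl((F^0)^K\to(F^1)^K\bigr)\simeq\coker\bigl(F^0_K\to F^1_K\bigr)=\coker(u)_K.
\end{equation}
Since $K$ is cyclic, $H^1(K,A)=\Hom(K/K^p,A)\simeq A$. The modules $F^0$ and $F^1$ have
the same rank, so $\dim\coker(u)=\dim A$. Therefore $\coker(u)=\coker(u)_K\simeq A$.
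It follows that $A$ is a quotient of $F^1$, and that $F^2$ is an injective envelope of $A$.

\noindent
(c) The subgroup $K_0$ of order $p$ of $K$ is central in $Q$. Put
$E=\langle c\rangle\times K_0$. By the K\"unneth formula,
$h^1(E,A)=h^1(\langle c\rangle,A)+h^0(E,A)$. Hence \eqref{eq:ineq} implies that
$H^1(\langle c\rangle,A)=0$.

\noindent
(d) By \eqref{eq:four} and \eqref{eq:per}, the image of the restriction is contained in
the image of $(F^1)^Q=N_{Q/K}(F^1)^K$, which is $N_{Q/K}H^1(K,A)\simeq N_{Q/K}A$. So
Fact~\ref{fact:free}(b), applied to $Q/K$, yields the claim.

\noindent
(e) For every subgroup $R$ of $Q$, dimension shifting identifies $H^2(R,A)$ with the
quotient of $\coker(u)^R$ by the image of $(F^1)^R=N_RF^1$, and this is compatible with
restriction. By (b), $K$ acts trivially on $\coker(u)$. So the image of $N_RF^1$ is zero
for $R=S$ and for $R=Q$, and the restriction is the inclusion
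$\coker(u)^Q\subseteq\coker(u)^S$.
\end{proof}

Two further facts will be needed for $p=2$.

\begin{fact}
\label{fact:mono}
Suppose that $h^1(Q,A)=h^0(Q,A)$, and let $M'$ be a submodule of a module $M$. Then
$\dim\Hom_Q(M',A)\leq\dim\Hom_Q(M,A)$.
\end{fact}

\begin{proof}
The space $\Hom_Q(M,A)$ is the kernel of $\Hom_Q(M,F^0)\to\Hom_Q(M,F^1)$. As
$F^0\simeq F^1$, it has the same dimension as the cokernel. Since $F^1$ is injective,
this cokernel maps onto the corresponding cokernel for $M'$.
\end{proof}

\begin{fact}
\label{fact:nat}
Let $M$ be a faithful module of dimension $3$ over $\F_2$ for the dihedral group $D_8$
of order $8$. Then $h^1(D_8,M)\geq2$.
\end{fact}

\begin{proof}
The group $D_8$ acts as the full unitriangular group. The elements fixing the invariant
plane pointwise form a four-group $S$, and $M\simeq\F_2[S]/\soc(\F_2[S])$ over $S$. Thus
$h^0(S,M)=2$ and $h^1(S,M)=h^2(S,\F_2)=3$. By \eqref{eq:ineq},
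$h^1(D_8,M)>h^0(D_8,M)=1$.
\end{proof}


\section{Derivations and automorphisms}
\label{s:der}
From now on $G$ is a finite non-abelian $p$-group, and $A$ is maximal among its
elementary abelian normal subgroups. We put
\begin{equation}
\label{eq:ZCD}
Z=Z(G),\qquad C=C_G(A),\qquad D=\{\,x\in C\mid[x,G]\subseteq A\,\}.
\end{equation}
Then $AZ\subseteq D\subseteq C$ and $A^G=A\cap Z$. We put $n=\dim A^G$. Abelian normal
subgroups of $G$ are left $G$-modules under conjugation, and are written additively when
regarded as such.

\subsection{Derivations}
\label{ss:der}
Let $\Der(G,A)$ denote the group of maps $\delta\colon G\to A$ satisfying
$\delta(gh)=\delta(g)+g\delta(h)$. The endomorphisms of $G$ which induce the identity on
$G/A$ are precisely the maps
\begin{equation}
\alpha_\delta\colon G\longrightarrow G,\qquad\alpha_\delta(g)=\delta(g)\cdot g,\qquad\delta\in\Der(G,A).
\end{equation}

\begin{fact}
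\label{fact:der}
Let $B$ be an abelian normal subgroup of $G$ containing $A$, and let $e\in H^2(G/B,B)$
be the class of the extension $G$.
\begin{itemize}
\item[(a)] The restrictions to $B$ of the elements of $\Der(G,A)$ are precisely the
$G$-homomorphisms $\phi\colon B\to A$ with $\phi_\ast(e)=0$ in $H^2(G/B,A)$.
\item[(b)] Let $\delta\in\Der(G,A)$ and $\phi=\delta\vert_A$. If
$\phi^{p-1}\circ\delta=0$, then $\alpha_\delta^p=\iid_G$.
\end{itemize}
\end{fact}

\begin{proof}
Part (a) is the exactness of $H^1(G,A)\to\Hom_G(B,A)\to H^2(G/B,A)$. For (b) note that
$\alpha_\delta$ acts on $A$ as $1+\phi$, and that $\sum_{i=0}^{p-1}(1+\phi)^i=\phi^{p-1}$.
Hence $\alpha_\delta^p(g)=\phi^{p-1}(\delta(g))\cdot g$.
\end{proof}

\subsection{Inner automorphisms}
\label{ss:inn}
For $x\in D$ put $\delta_x(g)=xgx^{-1}g^{-1}$. Then $x\mapsto\delta_x$ is a homomorphism
$D\to\Der(G/A,A)$ with kernel $Z$, and it maps $A$ onto the principal derivations. In
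particular, $D/Z$ is elementary abelian.

\begin{lem}
\label{lem:inn}
\textup{(a)} Let $H$ be a normal subgroup of $G$ with $A\subseteq H\subseteq C$. Suppose
that every automorphism of order $p$ which is trivial on $H$ and on $G/A$ is inner. Then
every element of $\Der(G/H,A)$ is of the form $\delta_x$ with $x\in C_D(H)$, and
\begin{equation}
\label{eq:H1}
H^1(G/H,A)\simeq C_D(H)/AZ.
\end{equation}

\noindent
\textup{(b)} Let $D_1$ be a subgroup with $AZ\subseteq D_1\subseteq D$. If $p$ is odd or
$D_1$ is abelian, then $\dim(D_1/AZ)\leq n$.
\end{lem}

\begin{proof}
(a) Let $\delta\in\Der(G/H,A)$. By Fact~\ref{fact:der}(b) and the hypothesis,
$\alpha_\delta$ is conjugation by some $x\in G$. Then $x$ centralizes $H$ and
$[x,G]\subseteq A$, i.e., $x\in C_D(H)$ and $\delta=\delta_x$. Conversely, $\delta_x$
vanishes on $H$ for all $x\in C_D(H)$.

\noindent
(b) The commutator subgroup of $D$ lies in $A$, which is central in $D$ and of exponent
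$p$. So in both cases $x\mapsto x^p$ is a homomorphism $D_1\to Z$. If $x\in D$ and
$x^p=1$, then $\langle A,x\rangle$ is an elementary abelian normal subgroup of $G$, and
thus $x\in A$. Hence $|D_1|\leq|A|\cdot|Z|=p^n|AZ|$.
\end{proof}


\section{Odd primes}
\label{s:odd}

\begin{thm}
\label{thm:odd}
Let $p$ be odd. Then $G$ has a non-inner automorphism of order $p$ which is trivial on
$Z$ and on $G/A$.
\end{thm}

\begin{proof}
Suppose that all automorphisms of order $p$ which are trivial on $Z$ and on $G/A$ are
inner. Put $B=AZ$, $Q=G/B$ and $K=C/B$, and let $e\in H^2(Q,B)$ be the class of $G$. By
Lemma~\ref{lem:inn},
\begin{equation}
h^1(Q,A)=\dim(D/B)\leq n=h^0(Q,A).
\end{equation}
Hence $K$ is cyclic, possibly trivial (cf. Thm.~\ref{thm:bal}(a)). As $B$ is central in
$C$, the group $C$ is abelian. So $C\neq G$, and $B/Z\simeq A/A^G$ is non-zero.

Let $\phi\colon B\to A^G$ be a non-zero $G$-homomorphism vanishing on $Z$. Then
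$\phi^2=0$. If $\phi_\ast(e)=0$ in $H^2(Q,A)$, then Fact~\ref{fact:der} provides an
automorphism of order $p$ which is trivial on $Z$ and on $G/A$, and which acts on $A$ as
$1+\phi\neq1$. Here we have used that $p-1\geq2$. By assumption, this automorphism is
conjugation by an element $y$, and $y^p\in Z$. We distinguish two cases.

\noindent
{\bf Case 1:} $K=\triv$. Then $D=B$ and $H^1(Q,A)=0$, so $A$ is free and $H^2(Q,A)=0$.
As $Q\neq\triv$, the norm $N_Q$ induces a non-zero map $\phi\colon B/Z\simeq A/A^G\to A^G$.
Thus an element of $Q$ acts on the free module $A$ as $1+N_Q$. This is impossible, since
all coefficients of $1+N_Q\in\F_p[Q]$ are non-zero.

\noindent
{\bf Case 2:} $K\neq\triv$. By Theorem~\ref{thm:bal}(a), the elementary abelian subgroup
$S=D/B$ of $K$ is non-trivial, and hence has order $p$. Let $S=\langle xB\rangle$, and
choose any $\phi$ as above. The restriction of $e$ to $S$ is the class of $x^p$ in
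$H^2(S,B)=B/pB$. Since $x^p\in Z$, the restriction of $\phi_\ast(e)$ to $S$ is zero. So
$\phi_\ast(e)=0$ by Theorem~\ref{thm:bal}(e). The resulting element $yB\in Q$ has order
$p$ and does not lie in $K$. By Theorem~\ref{thm:bal}(c), $A$ is free over
$\langle yB\rangle$. Hence $\phi^{p-1}\neq0$, a contradiction.
\end{proof}


\section{The prime $2$}
\label{s:two}
Every finite $2$-group of class $2$ or $3$ has a non-inner automorphism of order $2$
(cf. \cite{abd:2}, \cite{agw}). Throughout this section we assume, aiming at a
contradiction, that $p=2$ and that
\begin{equation}
\label{eq:hyp}
\text{every automorphism of order $2$ of $G$ is inner.}
\end{equation}
In particular, $G$ has class at least $4$. We put
\begin{equation}
Q=G/A,\qquad K=C/A,\qquad\baG=G/C=Q/K,
\end{equation}
and denote by $I$ the augmentation ideal of $\F_2[\baG]$. The group $\baG$ acts
faithfully on $A$.

\subsection{The centralizer of $A$}
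\label{ss:cent}

\begin{lem}
\label{lem:Dab}
The group $D$ is abelian.
\end{lem}

\begin{proof}
Suppose not, and let $D_1$ be a maximal abelian subgroup of $D$. Then
$AZ\subseteq Z(D)\subsetneq D_1\subsetneq D$, and $D_1$ is normal in $G$, as $D/A$ is
central in $Q$. By Lemma~\ref{lem:inn},
\begin{equation}
h^1(G/D,A)=\dim(Z(D)/AZ)<\dim(D_1/AZ)=h^1(G/D_1,A)\leq n.
\end{equation}
Theorem~\ref{thm:bal}(a), applied to $G/D$, shows that $C=D$. So $K$ is central in $Q$.
For $x\in D_1\setminus Z(D)$ the class of $\delta_x$ in $H^1(G/D_1,A)$ has non-zero
restriction to $C/D_1$. Thus, by Theorem~\ref{thm:bal}(d), $A\simeq\F_2[\baG]\oplus A_0$
for some module $A_0$. From Shapiro's lemma and \eqref{eq:H1} one obtains
\begin{equation}
d(K)+h^1(Q,A_0)=h^1(Q,A)=\dim(C/AZ)\leq d(K).
\end{equation}
Hence $A_0$ is free over $Q$. As $K\neq\triv$ acts trivially, $A_0=0$.

So $A\simeq\F_2[\baG]$, and its endomorphisms are the right multiplications. Under
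Shapiro's isomorphism $H^2(Q,A)\simeq H^2(K,\F_2)$ the right action of $\baG$ corresponds
to the conjugation action, which is trivial. By Fact~\ref{fact:der}(a), right
multiplication by any element of $I$ therefore extends to a derivation $G\to A$.

Suppose that $|\baG|\geq4$. Then multiplication by $N_{\baG}$ is a composite $\psi\phi$
of two right multiplications by elements of $I$. Let $\delta$ extend $\phi$. The
derivation $\psi\delta$ restricts to $N_{\baG}$ on $A$, and $N_{\baG}\psi\delta=0$. So
$\alpha_{\psi\delta}$ has order $2$. It is not inner, since $1+N_{\baG}\notin\baG$.
Hence $|\baG|\leq2$. But then $Q$ is abelian and $|A|\leq4$, and $G$ has class at most
$3$, a contradiction.
\end{proof}

\begin{prop}
\label{prop:cent}
The group $K$ is cyclic and non-trivial, $C$ is abelian, and $AZ\neq C$. Every element of
$\Der(Q,A)$ vanishes on $K$, and
\begin{equation}
\label{eq:ones}
h^0(Q,A)=h^1(Q,A)=h^2(Q,A)=h^1(\baG,A)=1.
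\end{equation}
Moreover, $A$ is a cyclic $\F_2[\baG]$-module which is not free, and $\dim A\geq3$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:inn} and \ref{lem:Dab}, $h^1(Q,A)=\dim(D/AZ)\leq n$. Suppose that
$K=\triv$. Then $D=A$, so $A$ is free and $G=A\rtimes Q$. The automorphism which is
$1+N_Q$ on $A$ and the identity on $Q$ has order $2$. Hence $1+N_Q\in Q$, i.e., $|Q|=2$,
and $G$ has class $2$, a contradiction.

Thus Theorem~\ref{thm:bal} applies. So $K$ is cyclic, $C$ is abelian, and $D/AZ$ is cyclic
of dimension $n$. Therefore $n=1$ and $AZ\neq C$. As $C$ is abelian, the derivations
$\delta_x$, $x\in D$, vanish on $C$. Together with Lemma~\ref{lem:inn}(a) and
Theorem~\ref{thm:bal}(b) this gives \eqref{eq:ones}, and shows that $A$ is cyclic. Since
$H^1(\baG,A)\neq0$, the module $A$ is not free over $\baG$. Finally, a faithful module of
dimension at most $2$ over $\F_2$ for a $2$-group is free.
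\end{proof}

We fix some more notation. Let $z$ be the generator of $A^G$, let $f\colon A\to\F_2$ be the
unique non-zero $G$-homomorphism, and let $zf$ be the endomorphism $a\mapsto f(a)z$. Note
that $f(z)=0$. By $J$ we denote the radical of the local ring $\End_G(A)$. It acts as zero
on the $1$-dimensional space $H^2(Q,A)$. So, by Fact~\ref{fact:der}(a),
\begin{equation}
\label{eq:ext}
\text{every $\phi\in J$ extends to an element of $\Der(G,A)$.}
\end{equation}
The maximality of $A$ implies that $A$ contains all involutions of $C$. Hence
$2C\simeq K$ is cyclic, and $A\cap2C=\langle z\rangle$. Let $k$ be the involution of $K$,
and let $\tA\subseteq C$ be the preimage of $\langle k\rangle$. Then
$2\tA=\langle z\rangle$.

\subsection{The action on $A$}
\label{ss:act}

\begin{lem}
\label{lem:half}
Let $\delta\in\Der(G,A)$, and suppose that $\phi=\delta\vert_A$ is non-zero and satisfies
$\phi\circ\delta=0$. Then $Z(Q)\not\subseteq K$, and $\phi$ has rank $\frac12\dim A$.
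\end{lem}

\begin{proof}
The automorphism $\alpha_\delta$ has order $2$, so it is conjugation by an element $y$ with
$y^2\in Z$. The image $\bar y$ of $y$ in $Q$ is central and acts on $A$ as $1+\phi$. Thus
$\bar y\notin K$. Moreover, $\bar y^2$ lies in the proper subgroup $AZ/A$ of the cyclic
group $K$, so $\bar y^2=k_1^2$ for some $k_1\in K$. Now Theorem~\ref{thm:bal}(c), applied
to the involution $\bar yk_1^{-1}$, yields the claim.
\end{proof}

\begin{lem}
\label{lem:J}
\textup{(a)} If $Z(Q)\subseteq K$, then $J^2=0$.

\noindent
\textup{(b)} The group $\baG$ is not abelian.
\end{lem}

\begin{proof}
Suppose that $J^m\neq0$ and $J^{m+1}=0$ for some $m\geq2$. Choose $\psi\in J^{m-1}$ and
$\phi\in J$ with $\psi\phi\neq0$, and extend $\phi$ to a derivation $\delta$
(cf. \eqref{eq:ext}). Then Lemma~\ref{lem:half} applies to $\psi\delta$. So
$Z(Q)\not\subseteq K$, which shows (a), and $\psi\phi$ has rank $\frac12\dim A>1$.

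Suppose that $\baG$ is abelian. As $A$ is cyclic, $J$ is then the image of $I$. Since
$\dim IA\geq2$ and the socle of $A$ is simple, one has $I^2A\neq0$. So there is an $m$ as
above, and $J^mA=\langle z\rangle$. Thus $\psi\phi$ has rank $1$, a contradiction.
\end{proof}

\begin{prop}
\label{prop:D8}
One has $\baG\simeq D_8$ and $\dim A\leq4$.
\end{prop}

\begin{proof}
{\bf Case 1:} $Q$ has a normal four-subgroup. As $k$ is central, there is such a subgroup of
the form $E=\langle k,c\rangle$. Then $[c,Q]\subseteq\langle k\rangle$ and $c\notin K$. By
Theorem~\ref{thm:bal}(c), $A$ is free over $\langle c\rangle$. So $c$ lifts to an involution
$\tc\in G$, and $A_1=A^{\langle c\rangle}=(c-1)A$ is a submodule of dimension
$\frac12\dim A$. Consider the submodule
\begin{equation}
L=\{\,l\in\tA\mid cl=-l\,\}
\end{equation}
of $\tA$. It satisfies $L\cap A=A_1$ and $|L:A_1|\leq2$, and $L/\langle z\rangle$ is
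elementary abelian. The derivation $\delta(g)=\tc\cdot g\tc g^{-1}$ takes its values in
$L$, because a product of two involutions is inverted by each of them. Its restriction to
$A$ is $c-1$.

Let $\psi\colon L\to A$ be a $G$-homomorphism with $\psi(z)=0$. The derivation $\psi\delta$
takes its values in $A_1$. Its restriction $\psi\circ(c-1)$ to $A$ vanishes on $A_1$ and has
rank less than $\dim A_1$. By Lemma~\ref{lem:half} this restriction is zero, i.e.,
$\psi(A_1)=0$. Hence the connecting map
$\Hom_Q(A_1/\langle z\rangle,A)\to\Ext^1_{\F_2[Q]}(L/A_1,A)$ is injective. By
\eqref{eq:ones} and Fact~\ref{fact:mono},
\begin{equation}
\label{eq:hom}
\dim\Hom_Q(M/\langle z\rangle,A)\leq1\qquad\text{for every non-zero submodule $M\subseteq A_1$.}
\end{equation}

Suppose that $\dim A_1\geq3$. Let $R$ be maximal among the normal subgroups of $Q$ which
contain $E$ and satisfy $\dim A^R\geq3$, and put $M=A^R$. Then $Q/R$ is non-trivial and acts
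faithfully on $M$. There is a homomorphism $M/\langle z\rangle\to\langle z\rangle$ of rank
$1$. By \eqref{eq:hom}, it is induced by $c'-1$ for every non-trivial $c'\in Z(Q/R)$. So
$Z(Q/R)=\langle c'\rangle$ has order $2$, and $c'$ fixes a hyperplane of $M$. The maximality
of $R$ now gives $\dim M=3$. Thus $Q/R$ is a subgroup of $D_8$ with centre of order $2$, and
$Q/R\neq\langle c'\rangle$, as $\dim M^Q=1$. Hence $Q/R\simeq D_8$. Since the inflation
$H^1(Q/R,M)\to H^1(Q,A)$ is injective, this contradicts Fact~\ref{fact:nat}.

Therefore $\dim A_1=2$ and $\dim A=4$. Let $S$ be the kernel of the action of $\baG$ on
$A_1\simeq A/A_1$. It is elementary abelian, has index at most $2$, and contains the image of
$c$. So $A^S=A_1$, and the exact sequence
\begin{equation}
0\longrightarrow A/A_1\longrightarrow\Hom(S,A_1)\longrightarrow H^1(S,A)
\end{equation}
gives $h^1(S,A)\geq2d(S)-2$. By \eqref{eq:ineq} and \eqref{eq:ones}, $h^1(S,A)\leq2$. Thus
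$d(S)\leq2$. As $\baG$ is not abelian, it has order $8$ and contains a four-group, i.e.,
$\baG\simeq D_8$.

\noindent
{\bf Case 2:} $Q$ has no normal four-subgroup. Being non-abelian, $Q$ is then dihedral,
semidihedral or generalized quaternion (cf. \cite[Thm.~5.4.10]{gor}). So
$Z(Q)=\langle k\rangle$, and there are $s_1,s_2\in G$ with $s_1^2,s_2^2\in\tA$ whose images
generate $Q$. Let $t$ be the image of $s_1s_2$ in the dihedral group $\baG$. The element
$t+t^{-1}\in I$ is central in $\F_2[\baG]$, and hence acts as an element of $J$. By
Lemma~\ref{lem:J}(a), $t^2+t^{-2}$ acts as zero. Thus $t^4=1$ and $\baG\simeq D_8$.

Extend $zf$ to a derivation $\delta$. By Lemma~\ref{lem:half}, the homomorphism
$f\circ\delta\colon G\to\F_2$ is non-zero. It vanishes on $A$, so we may assume that
$f(a)=1$ for $a=\delta(s_2)$. Then $a$ generates $A$. Let $X$ and $Y$ be the images of
$1+s_1$ and $1+s_2$ in $\F_2[\baG]$, so that $X^2=Y^2=0$. Then $IA=A_X+A_Y$, where $A_X$ and
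$A_Y$ are the submodules generated by $Xa$ and $Ya$. The ideal $I^4$ is spanned by
$N_{\baG}$, which annihilates $A$ (cf. Fact~\ref{fact:free}(b)). So $A_X$ is spanned by $Xa$,
$YXa$ and $XYXa$. Furthermore, $Ya=\delta(s_2^2)$ lies in the submodule $\delta(\tA)$, which
has order at most $4$. So $\dim A_Y\leq2$.

All non-zero submodules of $A$ contain $z$. Hence $\dim IA\leq3$ unless $\dim A_X=3$ and
$\dim A_Y=2$. In that case $XYXa=XYa=z$. So $YXa+Ya$ is annihilated by $X$ and $Y$, and lies
in $\langle z\rangle$. Thus $A_Y\subseteq A_X$, and again $\dim IA\leq3$.
\end{proof}

Choose $s_1,s_2\in G$ whose images are involutions generating $\baG$, and put $t=s_1s_2$. As
before, $X$ and $Y$ denote the images of $1+s_1$ and $1+s_2$ in $\F_2[\baG]$.

\begin{prop}
\label{prop:basis}
After interchanging $s_1$ and $s_2$ if necessary, $A$ has a basis $m_0,m_1,m_2,z$ such that,
for some $\eps\in\F_2$,
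\begin{equation}
\label{eq:basis}
\begin{aligned}
Xm_0&=m_1,&\qquad Xm_1&=0,&\qquad Xm_2&=z,\\
Ym_0&=\eps z,&Ym_1&=m_2,&Ym_2&=0.
\end{aligned}
\end{equation}
Moreover, there exists $x\in C$ with $s_1x=x$ and $s_2x=x+z$.
\end{prop}

\begin{proof}
By Fact~\ref{fact:nat} and \eqref{eq:ones}, $\dim A=4$. Let $a$ generate $A$. Suppose that
$Xa$ and $Ya$ are independent modulo $I^2A$. Then $I^2A=\langle z\rangle$. Neither $Xa$ nor
$Ya$ lies in the socle, so $YXa=XYa=z$. Thus $X$ and $Y$ commute on $A$, contradicting
Lemma~\ref{lem:J}(b).

So we may assume that $IA$ is generated by $m_1=Xa$. Then $m_1$, $m_2=Ym_1$ and $Xm_2=z$ form
a basis of $IA$. As $Y^2=0$, one has $Ya\in\langle m_2,z\rangle$, and $m_0=a$ or $m_0=a+m_1$
satisfies \eqref{eq:basis}.

The homomorphism $\baG\to\langle z\rangle$ with $s_1\mapsto0$ and $s_2\mapsto z$ is not a
principal derivation, since $Y$ maps the kernel $\langle m_1,z\rangle$ of $X$ onto
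$\langle m_2\rangle$. By Lemma~\ref{lem:inn}(a), it is nevertheless equal to $\delta_x$ for
some $x\in D\subseteq C$. This element has the required property.
\end{proof}

\subsection{The remaining extensions}
\label{ss:end}
By \eqref{eq:basis}, $t$ acts on $A$ with a single Jordan block. Thus
\begin{equation}
\label{eq:t}
A^{\langle t\rangle}=\langle z\rangle,\qquad\text{and}\qquad\nu=1+t+t^2+t^3\ \text{ acts on $A$ as $zf$.}
\end{equation}
The group $G$ is generated by $C$, $s_1$ and $s_2$. Defining relations are given by those of
$C$, the action of $s_1$ and $s_2$ on $C$, and
\begin{equation}
s_1^2=b_1,\qquad s_2^2=b_2,\qquad t^4=b_3,
\end{equation}
where $b_1,b_2,b_3\in C$ are fixed by $s_1$, $s_2$ and $t$, respectively. Hence one has the
following.

\begin{fact}
\label{fact:rel}
Let $\theta$ be an automorphism of the $G$-module $C$, and let $c_1,c_2\in C$ satisfy
\begin{equation}
\label{eq:rel}
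\begin{gathered}
\theta(b_1)=b_1+(1+s_1)c_1,\qquad\theta(b_2)=b_2+(1+s_2)c_2,\\
\theta(b_3)=b_3+\nu(c_1+s_1c_2).
\end{gathered}
\end{equation}
Then $\theta$ extends to an automorphism of $G$ which maps $s_i$ to $c_i\cdot s_i$.
\end{fact}

\begin{thm}
\label{thm:two}
No finite non-abelian $2$-group satisfies \eqref{eq:hyp}.
\end{thm}

\begin{proof}
We keep the notation introduced above. Let $\pi\colon C\to\F_2$ be the homomorphism with
kernel $A+2C$. Suppose that $\pi(b_2)=\eps\pi(b_3)$. Then $\theta=1+z\pi$, $c_1=\pi(b_1)m_2$
and $c_2=\pi(b_3)m_0$ satisfy \eqref{eq:rel}. The resulting automorphism is trivial on $A$
and on $Q$, but not on $C$. This contradicts Proposition~\ref{prop:cent}. Hence
\begin{equation}
\label{eq:pi}
\pi(b_2)\neq\eps\pi(b_3).
\end{equation}

\noindent
{\bf Case 1:} $\pi(b_2)=1$. Then $C=A+\langle b_2\rangle$. Write the element $x$ of
Proposition~\ref{prop:basis} as $x=y+jb_2$ with $y\in A$ and $j$ an integer. As $s_2$ fixes
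$b_2$, one has $Yy=z$. By \eqref{eq:basis}, this forces $\eps=1$ and $f(y)=1$. In particular,
$\pi(b_3)=0$ by \eqref{eq:pi}.

As $s_1$ fixes $x$, one has $j(s_1-1)b_2=Xy$. This element does not lie in
$\langle z\rangle=A\cap2C$, so $j$ is odd. Thus $C=A+\langle x\rangle$, and
$2C=\langle2x\rangle$ is central in $G$. The element $b_3\in A+2C$ is fixed by $t$, so it is
central as well (cf. \eqref{eq:t}). Therefore $(s_1^{-1}s_2^{-1})^4$, which is conjugate to
the inverse of $b_3$, is equal to that inverse. It follows that inverting $s_1$, $s_2$ and all
elements of $C$ preserves the defining relations. This defines an automorphism of order $2$
which is trivial on $A$ but not on $C$. Since $C=C_G(A)$ is abelian, it is not inner, a
contradiction.

\noindent
{\bf Case 2:} $\pi(b_2)=0$. Then $\eps=1$ and $\pi(b_3)=1$. Put $T=\langle b_3\rangle$. One
has $C=A+T$ and $A\cap T=\langle z\rangle$. By \eqref{eq:t}, $T=C^{\langle t\rangle}$, so $T$
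is a submodule. Extend $f$ to the $G$-homomorphism $f\colon C\to\F_2$ which vanishes on $T$.
For $i=1,2$ write $b_i=y_i+\tau_i$ with $y_i\in A$ and $\tau_i\in T$. As $s_i$ fixes $b_i$,
\begin{equation}
\label{eq:tau}
(s_i-1)y_i=(s_i-1)\tau_i\in A\cap T=\langle z\rangle.
\end{equation}
For $i=1$ this gives $f(b_1)=0$ (cf. \eqref{eq:basis}). We claim that $G$ has an automorphism
of order $2$ which acts on $A$ as $1+zf$. If $f(b_2)=0$, one may take $\theta=1+zf$ and
$c_1=c_2=0$ in Fact~\ref{fact:rel}.

Suppose that $f(b_2)=1$. Then \eqref{eq:basis} and \eqref{eq:tau} give $(s_2-1)\tau_2=z$. So
$\tau_2$ has order at least $4$. It lies in $2T$, because $\pi(b_2)=0$. Hence $|T|\geq8$ and
$|K|\geq4$. In $Q$ one has $K=\langle t^4\rangle$ and $s_its_i^{-1}\in t^{-1}K$. Thus $s_i$
acts on $K$, and therefore also on $T$, as multiplication by an integer congruent to $-1$
modulo $4$. Now \eqref{eq:tau} shows that $2\tau_2=z$ and $4\tau_1=0$. In particular,
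$2b_2=z$ and $\pi(b_1)=0$. Put
\begin{equation}
\theta=1+z(f+\pi),\qquad c_1=0,\qquad c_2=-b_2.
\end{equation}
Then $\theta(b_1)=b_1$, $\theta(b_2)=b_2+z$ and $\theta(b_3)=b_3+z$. On the other hand,
$(1+s_2)c_2=-2b_2=z$ and $\nu s_1c_2=f(y_2)z-4s_1\tau_2=z$. So \eqref{eq:rel} holds. The
resulting automorphism fixes $s_1$ and inverts $s_2$, and $\theta^2=1$. This proves the claim.

By \eqref{eq:hyp}, some element of $\baG$ acts on $A$ as $1+zf$. It is central and
non-trivial, so it is the image of $t^2$. But $t^2-1=(t-1)^2$ has rank $2$ on $A$, while $zf$
has rank $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
For non-abelian groups the assertion follows from Theorems~\ref{thm:odd} and \ref{thm:two}.
Let $G$ be abelian of order at least $p^2$. Choose a surjective homomorphism
$\chi\colon G\to\F_p$ and an element $w$ of order $p$ in its kernel. Then
$g\mapsto gw^{\chi(g)}$ is an automorphism of order $p$, and it is not inner.
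\end{proof}


\end{document}
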